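# A Sharp Criterion for Gaussian Resistance Noise near the Conductor–Insulator Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The resistance distribution of a granular film, modeled as an $N\times N$ network of resistors that break and recover at random, is studied analytically in the linear regime. We prove that it is asymptotically Gaussian if and only if $N/\xi\to\infty$, where $\xi$ is the percolation correlation length. Its distance from a Gaussian is at most $C_\varepsilon(\xi/N)^{1-\varepsilon}$, uniformly up to the percolation threshold. When $N/\xi$ is bounded, the non-Gaussianity persists at all sizes. However, it is not of Bramwell–Holdsworth–Pinton form: that distribution stays at a positive distance, uniformly in the size and the level of disorder.

## 1. Introduction and Model

Non-Gaussian resistance noise is regarded as a precursor of failure in conducting films, so it is important to know when it survives in large samples. Pennetta, Alfinito, Reggiani and Ruffo [1] addressed this question by simulating networks of linear size up to 125. They found that the deviations from Gaussianity generally fade as the size grows. Near the critical point of the conductor–insulator transition the deviations persisted, and were fitted by the Bramwell–Holdsworth–Pinton (BHP) distribution [2]. The boundary between the two behaviors was not determined.

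Rigorous work has treated the two sides separately. Central limit theorems for the effective conductance are known for conductances bounded away from zero and infinity [3–5]. Quantitative homogenization is known on supercritical percolation clusters at a fixed density [6], and for high-contrast media beyond a length polynomial in the contrast [7]. At the threshold itself, Đanković, Markering, Miller and Yuan [8] obtained the scaling limit of the resistance on the triangular lattice, and noted that their tightness argument extends to the square lattice. We know of no result on the shape of the distribution that is uniform as the threshold is approached. Here we prove such a result, which locates the boundary exactly.

We use the network of [1] in the limit of vanishing current, which is the limit in which its critical point is reached. The film has vertices $\{0,\dots,N\}^2$, and its left and right columns are perfectly conducting bars. Each edge is either a unit resistor (*open*) or an insulating defect (*closed*). Without Joule heating the edges break and recover independently. In the steady state each is therefore closed with a probability $p$ fixed by the two activation energies.

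We fix $p_0>0$ and take $p_0\le p\le 1/2$, where $1/2$ is the percolation threshold. The correlation length $\xi(p)$ is the smallest $n$ for which an $n\times n$ square has an open left–right crossing with probability at least $0.99$, and $\xi(1/2)=\infty$.

Let $R$ be the resistance between the bars. For a continuous, strictly increasing distribution function $\Psi$ on $\mathbb R$, the error of the best fit is
$$\Delta_\Psi(N,p)=\inf_{\mu\in\mathbb R,\ \sigma>0}\ \sup_x\Big|P(R\le x\mid R<\infty)-\Psi\Big(\frac{x-\mu}{\sigma}\Big)\Big|.$$
We write $\Phi$ for the Gaussian distribution function.

## 2. Results

**Theorem.** *The following bounds hold uniformly in $N\ge1$ and $p\in[p_0,1/2]$.*

*(a) For every $\varepsilon>0$,*
$$\Delta_\Phi(N,p)\le C_\varepsilon(\xi/N)^{1-\varepsilon}.$$
*For $N\ge C_\varepsilon\xi$ this is achieved by a Gaussian with $c\,\xi/N\le\sigma/\mu\le C_\varepsilon(\xi/N)^{1-\varepsilon}$.*

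*(b) For every $K$ and $\Psi$ there is $c>0$ such that $\Delta_\Psi(N,p)\ge c$ whenever $N\le K\xi$.*

*Hence, along any sequence $(N,p)$, the resistance is asymptotically Gaussian if and only if $N/\xi\to\infty$. Moreover, $\inf_{N,p}\Delta_\Psi>0$ for every non-Gaussian $\Psi$, in particular for the BHP distribution.*

We first show that resistances at the scale $\xi$ are comparable to a single number. We then show that potentials are almost Lipschitz above that scale, and deduce (a) and (b).

### 2.1 Percolation tools

We regard the film as part of an infinite lattice, and draw closed paths on the dual lattice. Put $B(z,r)=z+[-r,r]^2$. Let $A(z;r,r')$ consist of the edges of $B(z,r')$ not in $B(z,r)$. We omit $z$ when it is the origin.

Constants never depend on $N$ or $p$. Lengths are rounded to powers of two where necessary. The percolation estimates below are trivial at bounded scales, which we therefore ignore.

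We often use that the resistance between two sets is an extremal length:
$$\sup_{m\ge0}\ \Big(\min_\gamma\sum_{e\in\gamma}m_e\Big)^2\Big/\sum_e m_e^2,$$
where $\gamma$ runs over the open paths joining them.

An annulus has *four arms* if it has two open crossings in different clusters of the annulus. It has *five arms* if it has three edge-disjoint open crossings that are not all in one cluster. Denote the five-arm event by $\Omega(r,r')$, and the two probabilities by $\pi_4$ and $\pi_5$.

The following standard facts [9–12] hold at scales up to $K\xi$, for any fixed $K$.

**(P1)** Open and closed paths follow any corridor of fixed shape with probability at least $c$ (RSW). The number of edge-disjoint open crossings of a fixed shape has an exponential tail (BK). Also, at scales *above* $K\xi$, the open crossing probability of a rectangle of fixed shape tends to one as $K\to\infty$.

**(P2)** $\pi_5(r,r')\asymp(r/r')^2$, and for some $a>0$,
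$$c(r/r')^{2-2a}\le\pi_4(r,r')\le C(r/r')^{1+2a}.$$

**(P3)** Arms can be separated and glued [9; 10, §4]. Requiring them to be well separated and to land in prescribed zones changes their probability by a bounded factor. We write $\hat\Omega$ for this version of $\Omega$. Such arms in neighboring annuli can be joined at bounded cost, whatever is imposed away from the junction. Finally, outside an event of probability $\delta$ that is independent of $B(t)$, arms reaching radius $2t$ can be made well separated there, to a degree depending only on $\delta$.

Thus, if $U$ depends on $B(t)$, $O$ depends on $A(8t,64t)$, and $r\le t\le r'/512$, then
$$P(U\cap O\cap\Omega(r,r'))\ge c_\delta\big[P(U\cap\Omega(r,2t))-\delta P(U\cap\Omega(r,t))\big]\,P(O\cap\hat\Omega(4t,128t))\,(t/r')^2.\tag1$$

Call a family of events $O_t$ an *obstacle* if $O_t$ depends on $A(8t,64t)$ and $P(O_t\cap\hat\Omega(4t,128t))\ge c$.

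**Lemma 1.** *The probability that $\Omega(r,r')$ occurs, while no $O_t$ with $r\le t\le r'/64$ does, is at most $C(r/r')^{2+c}$.*

*Proof.* Let $k=256$ and $r_j=k^jr$, and first take $r'=r_{n+2}$. Let $U_j$ be the event that no $O_{r_i}$ with $1\le i<j$ occurs. Put $b_j=k^{2j}P(U_j\cap\Omega(r,2r_j))$, so that $b_0\le1$.

By (1) with $\delta=k^{-2}/2$,
$$P(U_j\cap O_{r_j}\cap\Omega(r,r'))\ge c\,(b_j-b_{j-1}/2)\,(r/r')^2,\qquad 1\le j\le n.$$
These events are disjoint, so (P2) gives $\sum_{j\le n}b_j\le C$. Hence some $b_j\le C/n$, and the probability in question is at most
$$k^{-2j}b_j\,\pi_5(2r_j,r')\le (C/n)(r/r')^2.$$
Fix $n$ with $C/n\le1/2$, and multiply over consecutive annuli of ratio $k^{n+2}$. ∎

### 2.2 Resistances below the correlation length

In this subsection all scales are at most $K\xi$. At $p=1/2$, estimates of this kind are due to [8], where tail bounds are also improved from scale to scale. We need them for $p<1/2$ as well, and give a direct proof.

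Let $D(z,r)$ be the largest resistance, measured in $B(z,2r)$, between the ends of an open path contained in $B(z,r)$.

Cut a self-avoiding open path each time it has moved a distance $t/2$. Assign each piece to the point $z\in(t/8)\mathbb Z^2$ nearest to its start. The piece lies in $B(z,t)$ and, unless it is the last, crosses $A(z;t/8,t/4)$. Let $h_z$ be the maximal number of edge-disjoint open crossings of this annulus. By the triangle inequality, the resistance between the ends of the path, measured within distance $3t$ of it, is at most
$$\sum_z(1+h_z)D(z,t),\tag2$$
where the sum is over the grid points near the path.

Put $b=8/a$. Let $q(r)$ be the smallest number $\ge1$ with $P(D(r)>q(r))\le\eta$. On dyadic scales define
$$\rho(r)=\max_{s\le r}\,(r/s)^a q(s).$$
Thus $\rho(kr)\ge k^a\rho(r)$ by construction.

**Lemma 2.** *For a suitable $\eta>0$, we have $P(D(r)>x\rho(r))\le x^{-b}$ for all $x\ge1$. Also $\rho(2r)\le C\rho(r)$.*

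*Proof.* We use induction on $r$. For $x\le x_1:=\eta^{-1/b}$ the bound follows from the definition of $q$. For $x>x_1$ take $k\asymp x^{1/10}$, $t=r/k$ and $h=(\log x)^2$. If $t<8$, then $D(r)\le Ck^2<x$.

Otherwise apply (2), which has $O(k^2)$ terms. All the $h_z$ are below $h$, except with probability $Ck^2e^{-ch}$. In that case, $D(r)>x\rho(r)$ forces one of two events:

- two disjoint boxes $B(z,2t)$ both have $D(z,t)>x\rho(t)/(Chk^2)$;
- one box has $D(z,t)>xk^a\rho(t)/(Ch)$.

By induction, the total probability is at most
$$Ck^2e^{-ch}+Ck^4(Chk^2/x)^{2b}+Ck^2\big(Ch/(xk^a)\big)^b.$$
This is below $x^{-b}$ if $x_1$ is large, which fixes $\eta$. Finally, (2) with $t=r/2$ gives $q(2r)\le C\rho(r)$. ∎

A union bound over $O(\delta^{-2})$ boxes gives the following consequence. Except with probability $C\delta^2$,
$$\text{every open path of diameter}\le\delta r\text{ that meets }B(r)\text{ has its ends at resistance}\le C\delta^{a/2}\rho(r)\text{ in }B(2r).\tag3$$

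Call $s$ a *record* if $\rho(s)=q(s)$. Let $H(s)$ be the event that both of the following hold:

- the thin rectangle $[-8s,8s]\times[-2s,2s]$ has an open left–right crossing;
- the square $B(4s)$ has left–right resistance at least $c_1\rho(s)$.

**Lemma 3.** *For a suitable $c_1>0$, we have $P(H(s))\ge c$ for every record $s$.*

*Proof.* Resistances are measured in $B(2s)$. With probability at least $\eta$, some self-avoiding open path $\gamma\subset B(s)$ has its ends at resistance at least $\rho(s)$.

The *width* of a path is its horizontal extent, and *lines* are the vertical lines $x_1\in\delta s\mathbb Z$. Choose successively $\delta$, $J$, and fixed multiples $w_2\gg w_1\gg w$ of $s$, with $w_2\ll\delta s$, so that each of the following fails with probability at most $\eta/10$.

1. Every open path in $B(s)$ of width at most $4\delta s$ has its ends at resistance at most $\rho(s)/10$. By (P1) such paths have diameter $O(\sqrt\delta\,s)$ with high probability, so (3) applies.
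2. At most $J$ edge-disjoint open paths in $B(s)$ join distinct lines.
3. Every open path of diameter at most $2w_2$ that meets $B(s)$ has its ends at resistance at most $\rho(s)/(32J)$.
4. No annulus $A(z;3w_1,w_2/2)$, with $z\in w_1\mathbb Z^2\cap B(2s)$ on a line, has four arms. The failure probability is $O\big((s/\delta w_1)(w_1/w_2)^{1+2a}\big)$.
5. No annulus $A(z;3w,w_1/2)$, with $z\in w\mathbb Z^2\cap B(2s)$, has both five arms and an open crossing confined to a half-plane $\pm(x_1-z_1)\ge-w$.

For item 5, the event that every open crossing of $A(8t,64t)$ enters $\{x_1<-t\}$ is an obstacle. Indeed, RSW provides a closed arc that leaves only a gap on the left for the open arms. By Lemma 1 and reflection, the failure probability is $O\big((s/w)^2(w/w_1)^{2+c}\big)$.

*Finding a bridge.* Trim $\gamma$ to its first and last visits $x,y$ to the lines. Then use the Hammersley–Welsh decomposition [13]. Cut at a rightmost point. On each half, cut at a leftmost point, then cut the remainder at a rightmost point, and so on, while the remainder has width greater than $4\delta s$.

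This leaves two narrow remainders and at most $J$ *bridges*. Each bridge has width greater than $4\delta s$ and lies in the vertical strip between its ends. By item 1, one bridge has ends $v,v'$ at resistance $\lambda\ge\rho(s)/(2J)$. We take $v$ to be its left end.

*Passing from points to boxes.* Take $z,z'\in w\mathbb Z^2$ within distance $w$ of $v,v'$. We claim that every open path from $B(z,3w)$ to $\partial B(z,w_2)$ inside $B(z,w_2)$ is connected to $v$ within that box.

If $v$ is within $w_1$ of a line, the claim follows from item 4. Otherwise $v$ is farther than $w_1$ from $x$ and $y$. Then $\gamma$ supplies two edge-disjoint arms of length $w_1$, both on one side of the vertical through $v$. A path violating the claim would contradict item 5. The same holds at $v'$.

Let $u$ be the potential of a unit current from $v$ to $v'$, which has energy $\lambda$. By item 3, $u$ differs from $u(v)$ by at most $\sqrt{\lambda\rho(s)/(32J)}\le\lambda/4$ at the points connected to $v$ in $B(z,w_2)$. The same holds at $v'$. So $\sum|\nabla u|\ge\lambda/2$ along every open path from $B(z,3w)$ to $B(z',3w)$. The resistance between these boxes is therefore at least $\lambda/4$.

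There are boundedly many pairs $(z,z')$. Fix one for which, with probability at least $c$, both of the following occur:

- $E^+$: an open path joins $B(z,w)$ to $B(z',w)$ in $Q=[z_1-w,z_1'+w]\times[-s,s]$.
- $E^-$: the resistance between $B(z,3w)$ and $B(z',3w)$, in the $w$-neighborhood of $Q$, is at least $\rho(s)/(8J)$.

*Attaching leads.* Let $L$ consist of $B(z,2w)$, $B(z',2w)$, and horizontal corridors of height $2w$ running outward from $z$ and $z'$ to $x_1=-8s$ and $x_1=8s$. Condition on the edges of $Q\setminus L$. Then $E^+$ is an increasing event of the edges of $L$, and $E^-$ is a decreasing event of the edges outside $Q\cup L$. By FKG and RSW we may add, at bounded cost:

- open circuits in $A(z;w,2w)$ and $A(z';w,2w)$, and open crossings of both corridors;
- closed paths across $B(4s)$ along the upper and lower sides of $Q\cup L$, within distance $w$ of it, joined by closed paths to the top and bottom of $B(4s)$.

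The thin rectangle is now crossed. Every open left–right crossing of $B(4s)$ contains a path from $B(z,3w)$ to $B(z',3w)$ in the $w$-neighborhood of $Q$. Hence $H(s)$ holds with $c_1=1/(8J)$. ∎

The same conditioning shows that $H(s)$ can be combined, at bounded cost, with further paths in disjoint corridors: open ones outside its square and closed ones outside its thin rectangle. We always add closed horizontal crossings of the square above and below the thin rectangle. We call the result an *element*.

**Lemma 4.** *Every interval $[r/C,r]$ contains a record.*

*Proof.* Let $s$ attain the maximum defining $\rho(r)$, and put $k=r/s$. Then $s$ is a record and $\rho(r)=k^a\rho(s)$. We may assume that $k$ is large.

Consider $ck^2$ disjoint boxes of radius $32s$ in $B(r/2)$. By (P3), each has probability at least $c\pi_4(s,r)$ of containing an element with the following connections. Its open ends are joined in $B(r)$ to the left and right sides of $B(r)$. Its closed paths are joined, within $|x_1|<r$, to the top and bottom of $B(2r)$.

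Every open path in $B(2r)$ between those two sides must traverse all such elements, so their resistances add. By (P2) and Lemma 2,
$$c\,k^{2a}\rho(s)\le E\,D(r)\le Ck^a\rho(s).$$
Thus $k\le C$. ∎

**Lemma 5.** *For every $\varepsilon>0$ there is $\Lambda$ such that the conductance across $A(r,4r)$ exceeds $\Lambda/\rho(r)$ with probability at most $\varepsilon$.*

*Proof.* Let $O_t$ be the event that the conductance across $A(8t,64t)$ is at most $C/\rho(t)$. This is an obstacle. To see it, place three elements of record scale comparable to $t$ in the annulus. Join them by closed arcs so that every open crossing traverses one of them. Route the three open arms through the elements, and the closed arms between them.

Now choose a set $S$ of open edges of $A(2r,3r)$ that meets every open crossing of $A(r,4r)$ and has minimal cardinality. Among such sets, minimize the set $X$ of vertices reachable from $B(r)$ without using $S$. By Menger's theorem and (P1), $|S|\le J$ with probability at least $1-\varepsilon/3$, for $J$ large.

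Each $e\in S$ lies on a crossing that uses no other edge of $S$. This crossing is in $X$ before $e$, and outside $X$ after it. So an annulus around $e$ that contains no edge of $S$, and whose outer box lies in $A(r,4r)$, has four arms.

If the outer box lies in $A(2r,3r)$, the annulus has five arms. Otherwise a single edge $f$ meets all its crossings in $X$. Replace the edges of $S$ in the hole by $f$. A path from $B(r)$ that avoids the new set cannot reach the hole, and so never meets $S$. The new set is therefore a cut, no larger than $S$, with a strictly smaller $X$. This is a contradiction.

Around a given point, at most $J$ dyadic annuli contain edges of $S$. Summing over their positions costs a power of a logarithm, and the remaining annuli are independent.

By (P2), the probability that $|S|\le J$ and some $e\in S$ lies within $\theta r$ of the boundary of $A(2r,3r)$ is at most
$$C_J\,\theta^{-1}|\log\theta|^J\,\theta^{1+2a}.$$
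Fix $\theta$ so that this is below $\varepsilon/3$.

Next use a grid of mesh $\theta'r$, with $\theta'\ll\theta$. Consider the event that $|S|\le J$ and some other $e\in S$ has no $O_t$, with $2\theta'r\le t\le\theta r/128$, around its nearest grid point. By Lemma 1 its probability is at most
$$C_J\,\theta'^{-2}|\log\theta'|^J(\theta'/\theta)^{2+c}.$$
Fix $\theta'$ so that this is below $\varepsilon/3$.

Outside these events, every open crossing of $A(r,4r)$ crosses one of at most $J$ annuli of conductance at most $C/\rho(\theta'r)$. By Lemma 2, the total conductance is at most $\Lambda/\rho(r)$. ∎

### 2.3 Potentials above the correlation length

Let $\ell$ be a power of two in $[K\xi,2K\xi)$, with $K$ a large constant. Put $\rho=\rho(\ell)$ and $M=N/\ell$. We may assume that $M$ is large.

Give open edges the conductance $g_e=\rho$ and closed edges a conductance $g_e=\tau>0$. All estimates are uniform in $\tau$ once it is small enough, given $N$ and $p$. We let $\tau\to0$ at the end. Write $\mathcal E(u,u')=\sum g\,\nabla u\,\nabla u'$, and let $\mathcal E(u;S)$ be the energy of $u$ on a set of edges $S$.

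Call $A=A(z;r,2r)$ *regular* if the following hold with a fixed constant $C$.

**(R1)** For all weights $m\ge0$, some open circuit in $A$ around the hole has $\sum m_e\le C(\sum_Ag_em_e^2)^{1/2}$.

**(R2)** Some cutoff $0\le\chi\le1$, equal to $1$ on the hole and $0$ on and outside the outer boundary, has $\mathcal E(\chi,\chi)\le C$.

**Lemma 6.** *Except with probability $C(n/\ell)^3e^{-ct/\ell}$, all annuli with center in a given square of side $n$ and radius $t\le r\le n$ are regular.*

*Proof.* Call $x\in\ell\mathbb Z^2$ *good* if two conditions hold. The four $4\ell\times\ell$ rectangles forming $A(x;\ell,2\ell)$ have lengthwise resistance at most $\Lambda\rho$ in the original unit network. The conductance across $A(x;\ell,4\ell)$ is at most $\Lambda/\rho$.

For $K$ large, a slightly longer and thinner version of each rectangle is crossed with high probability. Then (2), with $t=\ell/16$, and Lemma 2 give the first condition for $\Lambda$ large. Lemma 5 gives the second. So good sites form a finite-range dependent field with density as close to one as we wish.

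By [14], an annulus of radius $r$ contains $k\asymp r/\ell$ disjoint circuits of good sites, except with probability $Ce^{-cr/\ell}$. A union bound on the coarse lattice makes this simultaneous.

For (R1), each good site $x$ is surrounded by an open circuit of weight at most $C\sqrt{e_x}$, where $e_x=\sum_{A(x;\ell,2\ell)}g\,m^2$. Circuits of neighboring sites intersect. The best of the $k$ chains therefore contains a circuit of weight at most
$$Ck^{-1}\sum_x\sqrt{e_x}\le C\Big(\sum_xe_x\Big)^{1/2}.$$

For (R2), associate with each circuit of sites the function that equals $1$ inside it and equals the maximum of the sites' own cutoffs outside it. The average of these $k$ functions has energy at most $Ck^{-2}(r/\ell)^2\le C$. ∎

A *solution* in a box is a function $u$ that obeys Kirchhoff's law at the vertices of the film in the box that are off the bars, and is constant on any bar met by the box. We use boxes that meet at most two adjacent sides of the film.

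The conjugate $v$ is defined on faces and has increment $g_e\nabla u(e)$ across $e$. It is constant along a free side of the film. We also call $F=(u,v)$ a solution, and write $\operatorname{osc}_r$ for the oscillation on $B(z,r)$. If $A(z;r,2r)$ is regular, then
$$\operatorname{osc}_rF\le C\,\mathcal E(u;A(z;r,2r))^{1/2},\qquad \mathcal E(u;B(z,r))\le C(\operatorname{osc}_{2r}u)^2.\tag4$$

For the first bound, (R1) with $m=|\nabla u|$ controls $u$ on a circuit. The coarea formula for $\chi$ gives a dual circuit with
$$\sum|\nabla v|\le\sum_e g_e|\nabla u||\nabla\chi|\le C\mathcal E(u;A)^{1/2}.$$
Now use the maximum principle. Near the boundary of the film, set $m=0$ outside the film and use the component of the circuit that separates the hole from the exterior. This component meets every side of the film that it partly encloses, so the maximum principle still applies.

The second bound is Caccioppoli's inequality. It follows by testing with $\chi^2(u-\text{const})$, where the constant is the value on the bar if there is one.

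The two bounds give $\mathcal E(u;B(z,r))\le C\mathcal E(u;A(z;2r,4r))$. Hole filling then yields $\alpha\in(0,1)$ such that, over any range of regular scales,
$$\operatorname{osc}_sF\le C(s/r)^\alpha\operatorname{osc}_rF.\tag5$$

We consider two *potentials* $u$. On the film, $u$ equals $0$ and $1$ on the two bars, and test functions vanish on the bars. On a torus, $u$ is harmonic with horizontal period increment $1$ and vertical period increment $0$, and test functions are periodic.

In both cases put $G=\mathcal E(u,u)$. On the film, $G\to\rho/R$ as $\tau\to0$. Regularity at the scale of the sample implies
$$c\le G\le C_0.\tag6$$
The lower bound follows from (4), since $u$ changes by one across the sample. For the upper bound, build a competitor from boundedly many cutoffs covering a vertical line.

**Lemma 7.** *Let $g,g'$ differ only in $B(z,t)$ and be regular at all scales from $t$ up. Put $\beta(\varphi,\psi)=\sum(g'-g)\nabla\varphi\nabla\psi$. Then $G'-G=\beta(u,u')$. If $\varphi$ is a $g$-solution and $\psi$ is a $g'$-solution in $B(z,4t)$, then*
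$$|\beta(\varphi,\psi)|\le C\operatorname{osc}_{4t}\varphi\ \operatorname{osc}_{4t}\psi.\tag7$$
*Suppose also that (5) holds at $z$ for $g'$ with an exponent $\gamma$. Then, for $d$ between $16t$ and one eighth of the sample size,*
$$\mathcal E\big(u'-u;\,B(z,d)^c\big)^{1/2}\le C(t/d)^\gamma\operatorname{osc}_{4t}u.\tag8$$

*Proof.* Since $u'-u$ is a test function, $G=\mathcal E(u,u')$ and $G'=\mathcal E'(u,u')$. This gives the identity.

For (7), subtract from $\varphi$ and $\psi$ one of their values in the box, taking the value on the bar if there is one. Let $\chi$ be the cutoff of $A(z;t,2t)$. Then $\mathcal E(\varphi,\chi\psi)=\mathcal E'(\psi,\chi\varphi)=0$. Subtracting, and denoting edge averages by bars, we get
$$\beta(\varphi,\psi)=\sum g\,(\bar\psi\nabla\varphi-\bar\varphi\nabla\psi)\nabla\chi .$$
Now apply Cauchy–Schwarz and (4).

For (8), let $W$ be the energy on the left. Define a test function $\psi$ by
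$$\mathcal E'(\psi,\zeta)=\sum_{B(z,d)^c}g\,\nabla(u'-u)\nabla\zeta\quad\text{for all test functions }\zeta.$$
Then $\mathcal E'(\psi,\psi)\le W$, and $\psi$ is a $g'$-solution inside $B(z,d)$. Therefore
$$W=\mathcal E'(\psi,u'-u)=-\beta(u,\psi)\le C\operatorname{osc}_{4t}u\cdot(t/d)^\gamma\sqrt W,$$
by (7), (5) and (4). ∎

We shall use the moment form of the Efron–Stein inequality [15]. If $f^j$ is obtained from $f$ by resampling the $j$th of its independent variables, then for $q\ge2$,
$$\|f-Ef\|_q\le C_q\Big\|\Big(\sum_j(f-f^j)^2\Big)^{1/2}\Big\|_q.\tag9$$

**Lemma 8.** *Let $\delta,q>0$. Except with probability $C_{\delta,q}(r/\ell)^{-q}$, a box $B(z,r)$ of the full lattice carries two solutions that are uniformly within $\delta$ of $(x_1,\kappa x_2)/r$ and $(x_2,-\kappa x_1)/r$. Here $\kappa\in[c,C]$ is deterministic.*

*Proof.* Embed the box in a torus of side $n=8r$, and let $F$ be its potential and conjugate, lifted to the plane. Divide the torus into blocks of side $t\asymp\sqrt{n\ell}$, and put $k=n/t$. Let $\mathcal R$ be the event that all annuli of radius between $t$ and $n/8$ are regular. By Lemma 6, $P(\mathcal R^c)\le Ce^{-ck}$.

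Fix $x,y$ in one period cell, and let $f$ be a component of $F(x)-F(y)$. On $\mathcal R$ it is bounded, by (4) and (6). Truncate it at this bound.

Resample block $j$, and suppose that both configurations lie in $\mathcal R$. Let $o_j$ be the oscillation of $u$ on the box of radius $4t$ around the block. By (4) and (6), $\sum o_j^2\le C$.

Put $d=tk^{\alpha/4}$. The difference $F^j-F$ is a solution away from the block. Apply (8) and (4) to boundedly many boxes at each dyadic distance from the block. If $x$ and $y$ are farther than $d$ from the block and its translates, this gives $|f-f^j|\le C(t/d)^\alpha o_j$. For the other $O((d/t)^2)$ blocks, (5) applied to $F$ and $F^j$ adds a term $C(d/n)^\alpha$. Thus
$$\sum_j(f-f^j)^2\le C(t/d)^{2\alpha}+C(d/t)^2(d/n)^{2\alpha}\le Ck^{-\alpha^2/2}.$$
By (9), $f$ is within $\delta$ of its mean, except with probability smaller than any power of $1/k$.

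It remains to identify the mean. The event $\mathcal R$ is invariant under the lattice symmetries. So $E[F(y)-F(0)\mid\mathcal R]$ is additive in $y$, and hence linear. Its first component is $y_1/n$ by periodicity. By reflection, its second is $\kappa y_2/n$. Here $\kappa=E[G\mid\mathcal R]$, because the vertical period increment of $v$ is the total current.

A union bound over a fixed fine grid, together with (5), makes the estimate uniform in $x$ and $y$. Rescaling gives the first solution, and a quarter turn gives the second. ∎

The next proof follows the compactness method of Avellaneda and Lin [16]. It also uses a planar principle familiar from [17]: every linear combination of solutions preserves orientation.

**Lemma 9.** *Let $\varepsilon,q>0$. Except with probability $C_{\varepsilon,q}M^{-q}$, all solutions in boxes centered on the points of $\ell\mathbb Z^2$ in the film satisfy*
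$$\operatorname{osc}_sF\le C_\varepsilon(s/r)^{1-\varepsilon}\operatorname{osc}_rF,\qquad \ell M^\varepsilon\le s\le r\le N/8.\tag{10}$$

*Proof.* We show that there is $C_1$ with the following property. For every $\theta<1/8$ there is $\delta>0$ such that regularity down to scale $\delta r$, together with the conclusion of Lemma 8, implies
$$\operatorname{osc}_{\theta r}F\le C_1\theta\operatorname{osc}_rF.$$
Choosing $\theta$ with $C_1\theta\le\theta^{1-\varepsilon}$ and iterating then gives (10), by Lemmas 6 and 8 and a union bound.

First interpolate $F$. Tile the plane by squares of side $1/2$ centered at vertices, edge midpoints and face centers. Take $u$ constant on vertex squares, linear along the edge on edge squares, and bilinear on face squares. Interpolate $v$ in the dual way. The Jacobian of $(u,v)$ equals $4g_e(\nabla u(e))^2$ on edge squares and vanishes elsewhere. Hence every solution has nonnegative winding numbers along circles in the interior of the film.

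Suppose the property fails along a sequence with $\delta\to0$. Rescale so that $z=0$, $r=1$ and $\operatorname{osc}_rF=1$, and subtract constants. Along a subsequence, $\kappa$ converges and the film converges to the plane, a half-plane or a quadrant. By (5), $u+iv/\kappa$ converges locally uniformly, up to the boundary of the film, to a function $f$.

By (4), the energy measures have a subsequential limit $\nu$ that is locally finite, and
$$(\operatorname{osc}_{B(x,s)}f)^2\le C\nu(B(x,2s)).$$
Bounding difference quotients shows that $f\in W^{1,2}_{\rm loc}$. Stepanov's theorem shows that $f$ is differentiable almost everywhere.

Identify the plane with $\mathbb C$. The solutions of Lemma 8 converge, in the same normalization, to $x$ and $-ix$. So $f(x)-Ax-A'$ is a uniform limit of solutions, for all complex $A,A'$.

Suppose that $\bar\partial f(x_0)\ne0$ at an interior point of differentiability. Then $f(x)-f(x_0)-\partial f(x_0)(x-x_0)$ has winding number $-1$ on small circles around $x_0$. This is impossible for a uniform limit of solutions. Hence $\bar\partial f=0$ almost everywhere, and $f$ is holomorphic.

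The real part of $f$ is constant on a bar, and its imaginary part is constant on a free side. Schwarz reflection extends $f$ to the whole unit box, with bounded oscillation. Cauchy's estimate gives $\operatorname{osc}_\theta f\le C\theta$, with $C$ independent of $\theta$. This is a contradiction if $C_1$ is a large multiple of $C$. ∎

### 2.4 The Gaussian regime

We now prove (a). On the film put $Y=\min(G,C_0)$ and $s^2=\operatorname{Var}Y$. By (6), $Y=G\ge c$ except with probability $Ce^{-cM}$.

*Lower bound on the variance.* Take $\tau=0$; the bound then holds for small $\tau$ by continuity. For $z\in\ell\mathbb Z^2$, let $Z_z$ be the event that $A(z;\ell,2\ell)$ contains a closed circuit around the hole. Since $\ell\le2K\xi$, we have $P(Z_z)\ge c$.

By FKG, a configuration $\omega$ can be coupled with some $\omega'\le\omega$ of law $P(\cdot\mid Z_z)$. In $\omega'$ no current passes through $B(z,\ell)$. Using the potential $u$ of $\omega$ as a competitor, we get
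$$G(\omega')\le G(\omega)-\mathcal E(u;B(z,\ell)).$$
Consequently
$$-\operatorname{Cov}(Y,1_{Z_z})\ge c\,E\big[\mathcal E(u;B(z,\ell));\,G\le C_0\big].$$
Sum over the boxes that cover the film. The right-hand sides add up to at least $c$, whereas $\operatorname{Var}\sum_z1_{Z_z}\le CM^2$. Cauchy–Schwarz gives
$$s\ge c/M.\tag{11}$$

*Effect of one and two blocks.* Divide the film into $n\asymp m^2$ independent blocks, each contained in a box $B(z,t)$ covered by Lemma 9. Here $t\asymp\ell M^\varepsilon$ and $m=N/t$. Let $\partial_i$ denote the change produced by resampling block $i$.

Suppose that the configurations involved are regular at scales from $t$ up and satisfy (10). Then the potential oscillates by at most $Cm^{-1+\varepsilon}$ near each block, and (7) gives
$$|\partial_iY|\le Cm^{-2+2\varepsilon}.\tag{12}$$

Let blocks $i$ and $j$ be at distance $dt$, with $d$ larger than a constant. Let $\beta_i$ be the form of Lemma 7 for block $i$. Up to sign,
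$$\partial_j\partial_iG=\beta_i(u^j-u,\,u^{ij})+\beta_i(u,\,u^{ij}-u^i).$$

The two differences of potentials are solutions near block $i$. By (8) with $\gamma=1-\varepsilon$, the square root of their energy on the box of radius $dt/16$ around block $i$ is at most $C(dm)^{-1+\varepsilon}$. By (4) and (10), their oscillation near block $i$ is smaller by a further factor $Cd^{-1+\varepsilon}$. Thus (7), with (12) for nearby blocks, gives
$$|\partial_j\partial_iY|\le C(dm)^{-2+2\varepsilon},\qquad \sum_{i\ne j}|\partial_j\partial_iY|\le Cm^{-2+4\varepsilon}.\tag{13}$$

The exceptional configurations have probability smaller than any power of $1/M$, and $Y$ is bounded. They are therefore negligible in all the moments below.

*Normal approximation.* We use Chatterjee's method [18], in the form of Lachièze-Rey and Peccati [19, Theorem 4.2]. Let $X$ be the vector of blocks and $X'$ an independent copy. Let $X^I$ be obtained from $X$ by using $X'$ on the index set $I$, and let $\partial_i$ replace $X_i$ by $X'_i$. Define
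$$T_I=\sum_{i\notin I}\partial_iY(X)\,\partial_iY(X^I),\qquad T=\frac12\sum_{I\subsetneq\{1,\dots,n\}}\frac{T_I}{\binom n{|I|}(n-|I|)}.$$
Define $T'_I$ and $T'$ in the same way, with $|\partial_iY(X^I)|$ as the second factor. Their theorem implies that the Kolmogorov distance from $(Y-EY)/s$ to $\Phi$ is at most
$$\frac{\sqrt{\operatorname{Var}T}+\sqrt{\operatorname{Var}T'}}{s^2}+\frac C{s^3}\sum_i\big(E|\partial_iY|^6\big)^{1/2}.\tag{14}$$

By (12) and (13), resampling one of the $2n$ variables changes $T_I$ or $T_I'$ by at most $Cm^{-4+6\varepsilon}$. By (9), their standard deviations are at most $Cm^{-3+6\varepsilon}$. The weights in $T$ sum to $O(\log n)$. Using (11) and $m\asymp M^{1-\varepsilon}$, we find that (14) is at most
$$CM^2m^{-3+7\varepsilon}+CM^3m^{-4+6\varepsilon}\le CM^{-1+10\varepsilon}.$$
Also $s\le CM^{-1+3\varepsilon}$, by (9) and (12).

Let $\tau\to0$. Then $R=\rho/Y$ except with probability $Ce^{-cM}$, and $EY\asymp1$. For a standard Gaussian $Z$, the laws of $(1-s'Z)^{-1}$ and $1+s'Z$ are at Kolmogorov distance $O(s')$. Part (a) follows, after renaming $\varepsilon$, with $\mu=\rho/EY$ and $\sigma=\mu s/EY$. ∎

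*Remark.* If $N\ge C\xi\log(2\xi)$, one may take $\mu$ and $\sigma$ to be the actual mean and standard deviation of $R$ given $R<\infty$, as in [1]. Indeed, a finite $R$ is at most $CN^2$, so the event of probability $Ce^{-cM}$ is negligible in these moments. On its complement, expand $1/Y$ about $EY$ and use (9) with $q=4$.

### 2.5 The critical window

We now prove (b). Let $N\le K\xi$, so that $P(R<\infty)\ge c$. If $N$ is bounded, the conditional law has an atom of mass at least $c$, and (b) is immediate.

For large $N$, every crossing of the film crosses one of boundedly many annuli of size comparable to $N$. By Lemma 5, there is $x_0=c_2\rho(N)$ with
$$P(R\le x_0\mid R<\infty)\le1/4.$$

Next take $t=N/k$. By (P1), (2) and Lemma 2, a $4t\times t$ rectangle has lengthwise resistance at most $\Lambda\rho(t)$ with probability at least $c$, where $\Lambda$ does not depend on $k$. These events are increasing. So, with probability at least $c_3(k)$, they hold for all the rectangles around the sites of $t\mathbb Z^2$ covering the film.

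Averaging over rows, as in the proof of (R1), then gives
$$R\le C\rho(t)\le Ck^{-a}\rho(N).$$
For a large fixed $k$ we obtain $P(R\le x_0/2\mid R<\infty)\ge c_3$.

Suppose that a fit $(\mu,\sigma)$ has error at most $\min(1/4,c_3/2)$. Then
$$\frac{x_0-\mu}\sigma\le\Psi^{-1}(1/2),\qquad\frac{x_0/2-\mu}{\sigma}\ge\Psi^{-1}(c_3/2).$$
Hence $-\mu/\sigma\ge2\Psi^{-1}(c_3/2)-\Psi^{-1}(1/2)$. The fitted law thus gives a probability bounded below to negative resistances, which never occur. This proves (b).

Finally, a non-Gaussian $\Psi$ is at a positive Kolmogorov distance $d_0$ from the family of all Gaussians, by compactness. For $K$ large and $N\ge K\xi$, part (a) gives $\Delta_\Psi\ge d_0/2$. Part (b) covers $N\le K\xi$. This completes the proof of the Theorem. ∎

## 3. Conclusions

We have determined when the resistance of a randomly damaged film has Gaussian fluctuations in the linear regime. The necessary and sufficient condition is that the film contain a diverging number of correlation cells, however close it is to the threshold. The error bound matches, up to $\varepsilon$ in the exponent, the Berry–Esseen bound for $(N/\xi)^2$ independent terms.

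This makes precise the distinction drawn numerically in [1] between finite-size and persistent non-Gaussianity. It also shows that, in this regime, the BHP distribution is not a limit law along any route to the critical point from the conducting side, although it may be a useful approximate fit.

The proof uses the independence of the defects in the steady state. The Joule feedback at finite current, which is present in the simulations of [1], is not covered.
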